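\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sM}{\mathcal M}
\newcommand{\sT}{\mathcal T}
\newcommand{\sP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1.} \emph{#2}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Wr}{Wr}

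\begin{document}
\title[Nonvanishing and abelian varieties]{Nonvanishing over finite fields and the characterization of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nonvanishing conjecture for non-uniruled minimal models of any dimension over the algebraic closure of a finite field. For these varieties we deduce Kawamata's theorems on the Albanese morphism in Kodaira dimension zero, with no hypothesis on the action of Frobenius.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Varieties of Kodaira dimension zero}
By Kawamata \cite{Kaw}, a smooth complex projective variety $X$ with $\kappa(X)=0$ maps onto its Albanese variety, and it is birational to an abelian variety if $b_1(X)=2\dim X$. Hacon and Patakfalvi \cite{HP}, and then Hacon, Patakfalvi and Zhang \cite{HPZ}, proved this in characteristic $p>0$ with $\kappa$ replaced by the Frobenius stable Kodaira dimension $\kappa_S$. Their method needs a pluricanonical form which survives the Cartier operator, and \cite{HPZ} leaves open what happens for $\kappa$ itself.

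The difficulty is to produce pluricanonical forms from numerical information. This is also the subject of the nonvanishing conjecture and of its strengthening by Campana and Peternell \cite{CP}. Our main result proves both for non-uniruled minimal models over $\Fp$, with no restriction on the dimension, the prime $p$ or the singularities.

\begin{thm}\label{t-one}
Let $X$ be a normal projective variety over $\Fp$ which is not uniruled, and let $\Delta\ge0$ be a $\bQ$-divisor such that $K_X+\Delta$ is $\bQ$-Cartier and nef.
\begin{enumerate}
\item We have $H^0(X,m(K_X+\Delta))\ne0$ for some $m>0$.
\item Let $g:X\dashrightarrow Z$ be a dominant map to a projective variety and $H_Z$ an ample divisor. If $K_X+\Delta-\eta g^*H_Z$ is pseudo-effective on the graph of $g$ for some $\eta>0$, then $\kappa(K_X+\Delta)\ge\dim Z$.
\end{enumerate}
\end{thm}

Say that a smooth projective variety $X$ \emph{has a minimal model} if it is birational to a normal projective $X'$ with $K_{X'}$ a nef $\bQ$-Cartier divisor and $\kappa(K_{X'})=\kappa(X)$.

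\begin{thm}\label{t-two}
Let $X$ be a smooth projective non-uniruled variety over $\Fp$ which has a minimal model. Assume that $\kappa(X)=0$.
\begin{enumerate}
\item The Albanese morphism is surjective and separable. In particular $b_1(X)\le2\dim X$.
\item Equality holds if and only if $X$ is birational to an abelian variety.
\end{enumerate}
\end{thm}

We neither use nor prove abundance. Uniruled varieties, other ground fields and varieties not known to have a minimal model remain outside the scope of \eqref{t-two}, which therefore complements \cite{HP,HPZ} without containing them.

\subsection{Nonvanishing over the complex numbers}
Nonvanishing and abundance in characteristic zero are the subject of the recent preprint \cite{OAI}. Its induction uses the minimal model program, Hodge modules, positive currents and the subadditivity of Kodaira dimension, which can fail in characteristic $p$ \cite{CEKZ}.

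We take one essential idea from \cite{OAI}. There, jets on a projective bundle over $X\times X$ are bounded by a Frobenius determinant whose rank drops on the diagonal, and the bound yields either a multisection or a family of correspondences. Lemma \ref{l-frob} is a version of this argument with several factors. As in \cite{OAI}, base loci are followed by the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL} (see also \cite{AI}), which here requires a new proof because families can be inseparable.

\subsection{Nonvanishing in positive characteristic}
Nonvanishing for terminal threefolds with $p>5$ is due to Xu and Zhang \cite{XZ}; see \cite{BWX} for abundance for threefolds with $p>42$. In arbitrary dimension, the Albanese morphism has been treated under Frobenius stability assumptions \cite{HP,HPZ,Bau} and when $-K_X$ is nef \cite{EP}.

We work with the following class of pairs, over any algebraically closed field of characteristic $p$.

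\begin{defn}
A Cartier divisor $M$ on a projective variety $X$ is \emph{arithmetically nef} if it is the pullback of a nef divisor under a morphism of schemes from $X$ to a projective variety over $\Fp$. Let $X$ be normal and $H$ ample. The pair $(X,M)$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $M$ is arithmetically nef,
\item[(A2)] for each rational $\eta>0$ there is $m>0$ such that $mM+\eta H-K_X$ is $\bQ$-effective, and
\item[(A3)] $X$ has no covering family of rational curves of $M$-degree zero.
\end{itemize}
We call $M$ \emph{pencil-free} if there is no pencil, with moving part $P$ on a birational model, such that $CM-P$ is pseudo-effective for some $C$.
\end{defn}

Here $\bQ$-effective means $\bQ$-linearly equivalent to an effective divisor. Theorem \ref{t-one} holds for all admissible pairs, see \eqref{t-general}. It follows from the next statement, which replaces the positivity of direct images.

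\begin{thm}\label{t-m}
Let $\sX\to\Gamma$ be a fibration of a normal projective variety over a smooth curve, with fiber class $F$. Let $\sM$ be a pseudo-effective Cartier divisor on $\sX$ which is admissible and pencil-free on the normalized reduced geometric generic fiber. Then $\sM+\eta F$ is $\bQ$-effective for every rational $\eta>0$.
\end{thm}

An induction based on $F$-adjunction reduces the proof to a variety $Y$ on which every proper fibration has a larger ratio of numerical dimension to dimension. The Frobenius determinant then gives an alternative. Either $Y$ corresponds to an algebraic group, which arithmetic nefness excludes, or the divisor has a rational section $s$ which is nearly a quotient of two sections of any system of linear series stable under differentiation. We apply this to a system on the boundary of the pseudo-effective cone, and a count of sections on the square of the family removes the poles of $s$.

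\subsection{Organization}
Section \ref{s-pre} collects facts on positivity, jets and the cotangent sheaf. Section \ref{s-jets} shows that certain base loci are fibers \eqref{p-fib} and excludes the algebraic group \eqref{p-group}. Theorem \ref{t-m} is proved in Section \ref{s-nv}, and Theorems \ref{t-one} and \ref{t-two} in Section \ref{s-geo}.

\section{Preliminaries}\label{s-pre}

The ground field $\kk$ is algebraically closed of characteristic $p$. We may and do assume that it is uncountable. The letter $q$ denotes a power of $p$, and $C$ a positive constant which may change from line to line.

\subsection{Positivity}
Let $Z$ be a projective variety of dimension $n$. A \emph{generic point} is a point with values in an algebraically closed extension of $\kk$ which lies over the generic point of $Z$; we extend scalars without comment. A \emph{generic curve} is a nonconstant map from a smooth projective curve whose image contains a generic point.

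A \emph{fibration} of $Z$ is given by an algebraically closed subfield of $\kk(Z)$. Its \emph{fiber} is the reduced closure of the fiber through a generic point. Suppose that a subvariety $W(\xi)\ni\xi$ is attached to each generic point, compatibly with field embeddings over $\kk$, and that $W(y)=W(\xi)$ for generic $y\in W(\xi)$. Then $W(\xi)$ is the fiber of a fibration, as one sees by taking Chow points.

Cartier divisors are identified with their pullbacks to birational models. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. This can be tested on generic curves \cite[Theorem 2.22]{FL}. A \emph{linear system} is a finite dimensional subspace $0\ne S\subset\kk(Z)$. In intersection numbers and in the relation $\preceq$, it stands for its moving part on a model.

For $P$ nef and $L$ nef and big, Siu's inequality \cite[2.2.15]{Laz} says
\begin{equation}\label{e-siu}
P\preceq n\,\frac{P\cdot L^{n-1}}{L^n}\,L .
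\end{equation}
For a fibration over a curve, with fiber $F$ of dimension $e$, put $\lambda(D)=\sup\{t\mid tF\preceq D\}$. If $L$ is nef and big, then
\begin{equation}\label{e-lambda}
\lambda(L)\,L^e\cdot F\le L^{e+1}\le(e+1)\lambda(L)\,L^e\cdot F .
\end{equation}

For $L$ ample, $\eps(L)$ denotes the Seshadri constant at a generic point $\xi$. It is monotone for $\preceq$. If $t<\eps(L)$, then $kL$ generates $kt$-jets at $\xi$ for $k\gg0$. If $W\ni\xi$ has dimension $e>0$, and the effective divisor $P$ does not contain $W$, then
\begin{equation}\label{e-sesh}
L^e\cdot W\ge\eps(L)^e,\qquad P\cdot L^{e-1}\cdot W\ge\ord_\xi(P)\,\eps(L)^{e-1}.
\end{equation}

Let $M$ be nef of numerical dimension $\nu=\nu(M)<n$, and $H$ ample. Put
$$L_m=mM+H,\qquad h_m(D)=\frac{D\cdot L_m^{n-1}}{L_m^n}.$$
Call $D$ \emph{null} if $D\cdot M^\nu\cdot H^{n-\nu-1}=0$, that is, if $h_m(D)=O(1/m)$. Integral effective divisors which are not null satisfy $h_m\ge1/C$. By \eqref{e-siu}, a nef divisor $P$ is null if and only if $P\preceq CM$. By \eqref{e-sesh},
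\begin{equation}\label{e-pf}
\eps(L_m)\ge m^{\nu/n}/C\ \text{ for all }m\quad\Longrightarrow\quad M\text{ is pencil-free}.
\end{equation}

\subsection{Jets}
Let $K=\kk(Z)$, let $x_1,\dots,x_n$ be a separating transcendence basis, and let $\partial^\alpha$ be the Hasse derivatives. Write $j_q(f)=(\partial^\alpha f)_{0\le\alpha_i<q}$. These are the coordinates of $1\otimes f\in K\otimes_{K^q}K$. We use three standard facts.
\begin{itemize}
\item[(H1)] If $Z$ is normal and finitely many prime divisors are given, there is $D_0\ge0$ such that $\partial^\alpha H^0(D)\subset H^0(D+|\alpha|D_0)$ for all $D$ supported on them. Indeed, by Eisenstein's theorem the poles of the Taylor coefficients of local coordinates grow linearly.
\item[(H2)] The $K$-linear relations among $j_q(f_1),\dots,j_q(f_N)$ are spanned by the $K^q$-linear relations among the $f_i$. So a system which generates $nq$-jets at a generic point spans $K$ over $K^q$.
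\item[(H3)] For $N=q^n$, put $\Wr(f_1,\dots,f_N)=\det(j_q(f_i))$. Multiplying all $f_i$ by $g$ multiplies $\Wr$ by $g^N$. The form $\Wr\cdot(dx_1\wedge\dots\wedge dx_n)^{N(q-1)/2}$ is independent of the coordinates, so it is regular at smooth points where the $f_i$ are. Both claims follow by filtering $K\otimes_{K^q}K$ by the powers of its maximal ideal.
\end{itemize}

\subsection{Arithmetically nef divisors}
For a flat projective morphism of relative dimension $e$, the Deligne pairing $\langle D_0,\dots,D_e\rangle$ is a divisor class on the base. Its degree on a curve is $D_0\cdots D_e$, computed over that curve. For $e=0$ it is the norm. By spreading out and flattening, a pairing of arithmetically nef divisors is arithmetically nef on a suitable model. Very ample divisors are arithmetically nef.

\begin{lem}\label{l-tors}
An arithmetically nef, numerically trivial divisor $M$ on a normal projective variety $X$ is torsion.
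\end{lem}
\begin{proof}
Spread out to a flat morphism $f:\sX\to B$ of projective varieties over $\Fp$, of relative dimension $n$, with $M$ nef and $H$ ample on $\sX$. Put $D=\langle M,H,\dots,H\rangle/(H|_X)^n$. Over a generic curve of $B$, the nef classes $M$ and $F$ satisfy $M\cdot F\cdot H^{n-1}=0$, so they are proportional by the Hodge index theorem. Hence $M-f^*D$ has degree zero on all generic curves and is numerically trivial. Over $\Fp$ such a divisor is torsion.
\end{proof}

\subsection{The cotangent sheaf}
The next lemma follows the arguments of Miyaoka, Shepherd-Barron and Moriwaki with inseparable covers; compare \cite{Mor,Lan15}. Recall that the Harder--Narasimhan filtration of a high Frobenius pullback of a sheaf has strongly semistable factors, and that strong semistability is preserved by tensor and symmetric powers \cite[Theorems 2.7 and 6.1]{Lan04}, \cite{RR}. We call the normalized slopes of these factors the \emph{strong slopes}.

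\begin{lem}\label{l-slope}
If $(X,M)$ is admissible and $M$ is not big, then the strong slopes of $\Omega_X$ with respect to $h_m$ are at most $C/m$.
\end{lem}
\begin{proof}
Let $n=\dim X$. By (A2), $h_m(K_X)\le C/m$. On a normal finite purely inseparable cover $X'\to X$ define $h_m$ using the pullback of $L_m$. Rational curves through a generic point have $L_m$-degree at least $m$ by (A3). So bend and break \cite{MM} gives
\begin{equation}\label{e-bb}
h_m(K_{X'})\ge-2n/m .
\end{equation}
Put $\gamma=|h_m(K_X)|+4np/m$. Recall that the quotient by a $p$-closed foliation $\sP$ has canonical class $K-(p-1)c_1(\sP)$, after pullback \cite[Corollary 3.4]{Eke}.

Let $\sP$ be a step of the strong Harder--Narasimhan filtration of $\sT_X$ at which the slope drops by more than $\gamma$. We claim that $\sP$ is defined on $X$. Let $X_0\to X$ be the cover generated by its Pl\"ucker coordinates, and let $X_i$ be the normal cover with function field $\kk(X)\kk(X_0)^{p^i}$. The Pl\"ucker coordinates of the $i$-th Frobenius pullback $\sP_i\subset\sT_i$ of $\sP\subset\sT_X$ generate $X_i$. So the second fundamental form embeds $\sT_{X_i/X}$ in $\mathcal Hom(\sP_i,\sT_i/\sP_i)$, whose slopes are less than $-\gamma$. As $X_{i+1}=X_i/\sT_{X_i/X}$, the assumption $X_0\ne X$ would give $h_m(K_{X_0})<h_m(K_X)-\gamma$, against \eqref{e-bb}.

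The smallest strong slope of $\sT_X$ is at most $\gamma$. If the largest exceeds $n\gamma$, there is a step $\sP$ as above with all slopes greater than $\gamma$. The maps from $\wedge^2\sP$ and from the Frobenius pullback of $\sP$ to $\sT_X/\sP$ vanish, so $\sP$ is a $p$-closed foliation. Then the cover $(X/\sP)^{1/p}\to X$ violates \eqref{e-bb}. Thus the strong slopes of $\sT_X$ are at most $n\gamma$. Since its degree is at least $-\gamma$, they are at least $-n^2\gamma$.
\end{proof}

In particular, on the smooth locus the bundle of $i$-jets of a divisor $D$ has strong slopes at most $h_m(D)+Ci/m$. The same holds, with $i=nq$, for the bundle in which $j_q$ takes values.

\section{Jets at a generic point}\label{s-jets}

\subsection{Counting sections}
For a finite dimensional $\kk$-subspace $I\subset\kk(Z)^N$, let $\rk I$ be the dimension of its $\kk(Z)$-span. The wedge products of $\rk I$ elements of $I$ form a linear system $\det I$, defined up to multiplication by a function.

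\begin{lem}\label{l-count}
Let $H$ be very ample on $Z$ and $n=\dim Z$. Suppose that $\det I'\cdot H^{n-1}\le\mu\,\rk I'\,H^n$ for all nonzero $I'\subset I$. Then
$$\dim I\le2(2\mu+n+1)^n\,H^n\,\rk I .$$
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of $H^n$ points cut out by $n$ general hyperplanes. Near $\Sigma$, the space $I$ generates a subbundle of $\sO^N$ of rank $r=\rk I$. Let $I'\subset I$ consist of the vectors of order greater than $2\mu$ at each point of $\Sigma$. Its codimension is at most $r(2\mu+n+1)^nH^n$.

The hyperplanes define a map $Z\dashrightarrow\bP^{n-1}$. On the regular model of its generic fiber, $I$ generates a bundle of degree at most $r\mu H^n$, all of whose quotients have non-negative degree. The saturation of the subsheaf generated by $I'$ has degree at least $(\lfloor2\mu\rfloor+1)H^n\rk I'$. Hence $\rk I'\le r/2$, and we conclude by induction.
\end{proof}

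\subsection{Base loci are fibers}
Let $L$ be ample on $Z$, let $V_k=H^0(kL)$, and let $\xi$ be a generic point. Let $\rho_k(i)$ be the number of conditions imposed on $V_k$ by $\ord_\xi\ge i$. Let $I_k(i)$ be the quotient of $V_k\otimes V_k$ by the sections of order at least $i$ along the diagonal. Taylor expansion in one variable presents $I_k(i)$ as a space of vectors over $\kk(Z)$, of rank $\rho_k(i)$. We say that \emph{$(J)$ holds up to $t_1$ with constant $C_0$} if
$$\dim I_k(kt)\le C_0\,\rho_k(kt)\,k^nL^n\qquad\text{for all }0<t\le t_1\text{ and }k\gg0 .$$
Let $B_t(\xi)$ be the union of the components through $\xi$ of the common zero locus of all $\sigma\in V_k$, $k\ge1$, with $\ord_\xi\sigma\ge kt$. It has positive dimension if $t>\eps(L)$.

\begin{prop}\label{p-fib}
There is $C_1=C_1(n,C_0)$ with the following property. If $(J)$ holds up to $C_1t_0$ with constant $C_0$, then for some $t\in[t_0,C_1t_0]$ the locus $B_t(\xi)$ is the fiber of a fibration, and
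$$L^e\cdot B_t(\xi)\le C_1t^e,\qquad e=\dim B_t(\xi).$$
\end{prop}
\begin{proof}
The pairs $(\xi,y)$ with $y\in B_t(\xi)$ sweep out finitely many subvarieties of $Z\times Z$, each containing the diagonal. Let $\mathcal W(\xi)$ be the set of components through $\xi$ of their fibers over $\xi$ under the \emph{second} projection.

\step{1}{Let $W\in\mathcal W(\xi)$, $\tau\in V_j$ and $\mu\ge t$. If $\ord_\xi\tau\ge Cj\mu$, then $\ord_W\tau\ge j\mu$.}

Let $f(k)$ be the number of conditions imposed on $V_k$ by $\ord_W\ge kt$. Take $\sigma\in V_k\otimes V_k$ of order at least $2kt$ along the diagonal. Its derivatives of order at most $kt$ in the first variable have order at least $kt$ along the diagonal, so they vanish on the above subvarieties. Thus $\ord_W\sigma(\cdot,\xi)\ge kt$. If the sections $\sigma(\cdot,\xi)$ span a subspace of codimension $c$, choose a complement $V'\subset V_k$ defined over $\kk$. Then $V'\otimes V_k$ injects into $I_k(2kt)$. So $(J)$ gives
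$$f(k)\le c\le C\rho_k(2kt).$$

Suppose that $\ord_W\tau<j\mu$. Multiplying a power of $\tau$ by a section which is nonzero at $\xi$, we may assume $\mu=t$. Write $\ord_\xi\tau=jt'$ and $g=\lceil kt/jt'\rceil$. For $k'\le k$, multiplication by $\tau^g$ raises $\ord_W$ by at most $jgt$, and it produces sections with $\ord_\xi\ge k't$. Since $\ord_\xi\ge\ord_W$, we get
$$f(k')\ge f(k'-jg)+\rho_{k'}(k't).$$
The limit $\rho(t)=\lim\rho_k(kt)/k^n$ is the volume of the part $\{\sum u_i\le t\}$ of the Okounkov body of $L$ for the graded lexicographic valuation at $\xi$ \cite{KK}. This body is convex and contains $0$, so $\rho(2t)\le2^n\rho(t)$. Iterating the last inequality over $k/2\le k'\le k$ gives $(t'/2t-2)\rho(t)\le C\rho(2t)$. Hence $t'\le Ct$, as claimed.

\step{2}{There is a fibration whose fiber $\Phi_t$ contains $B_t(\xi)$, such that sections of $V_j$ with $\ord_\xi\ge C^njt$ have order at least $jt$ along $\Phi_t$.}

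Start with $W_0=\{\xi\}$. Let $W_{i+1}$ be the closure, over the field of $\xi$, of a member of $\mathcal W(y)$ for a generic point $y$ of $W_i$. These varieties are irreducible and increasing. Let $\Phi_t$ be one of the largest possible dimension; it is reached in at most $n$ steps. For generic $y\in\Phi_t$, maximality shows that $\Phi_t$ contains all members of $\mathcal W(y)$, and hence every variety built from $y$ in this way. As $y$ and $\xi$ are conjugate over $\kk$, it follows that $\Phi_t$ is unique and is also the variety attached to $y$. So it is the fiber of a fibration. The relation of lying in the same fiber is symmetric, so $B_t(\xi)\subset\Phi_t$. The last assertion follows from Step 1, applied at most $n$ times.

\step{3}{Conclusion.}

We have $\Phi_t\subset B_{C^nt}(\xi)\subset\Phi_{C^nt}$. For one of the values $t=C^{ni}t_0$, $0\le i\le n$, these three coincide; call them $\Phi$. Let $(R,\fp)$ be the local ring at the generic point of $\Phi$. For some $j$, the sections of $V_j$ with $\ord_\xi\ge C^njt$ generate a $\fp$-primary ideal $\mathfrak a\subset\fp^{\lceil jt\rceil}$. Refining the filtration by powers of $\mathfrak a$, we obtain a composition series of $R/\fp^{\lceil jkt\rceil}$ whose factors are generated by elements of $V_{jk+c}$, with $c$ independent of $k$. So the image of $V_{2jk+c}$ in this ring has dimension at least $(jkt)^{n-e}h^0(\Phi,jkL)/C$. By Step 2 its dimension is at most $C(jkt)^n$. Letting $k\to\infty$ gives the bound.
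\end{proof}

\subsection{Correspondences}

\begin{prop}\label{p-group}
Let $Y$ be a normal projective variety of dimension $d$, let $A$ be ample, and let $\Theta$ be arithmetically nef with $0<\nu=\nu(\Theta)<d$. Assume that $\eps(m\Theta+A)\ge m^{\nu/d}/C$ for all $m$. Then there are no fibrations of $Y^2$ and $Y^3$, with fibers $\Psi_2$ and $\Psi_3$, such that
\begin{enumerate}
\item $\Psi_2$ and $\Psi_3$ are generically finite and dominant over each factor,
\item the three projections of $\Psi_3$ to $Y^2$ are fibers of the first fibration, and
\item $\Theta\boxtimes\Theta$ has numerical dimension at most $\nu$ on $\Psi_2$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that they exist. Call two nef divisors \emph{equivalent} if each is $\preceq$ a multiple of the other.

\step{1}{We may assume that $Y$ is birational to a connected algebraic group $\bG$, and that $\Theta$ is equivalent to its generic left translate.}

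Let $(x_1,x_2,x_3)$ be generic and let $\tau_{ij}$ be the image of $(x_i,x_j)$ in the base of the first fibration. These six tuples have transcendence degree $d$. In each of the triples $(\tau_{ij},x_i,x_j)$ and $(\tau_{12},\tau_{23},\tau_{13})$, every member is algebraic over the other two. All other triples are independent. Hrushovski's group configuration theorem \cite[Chapter 5, \S4]{Pil} says that such data come from a group: after extending $\kk$, there are a connected algebraic group $\bG$ and independent generic points $g_i\in\bG$ such that $x_i$ is interalgebraic with $g_i$, and $\tau_{ij}$ with $g_jg_i^{-1}$.

For $i=1,2$, regard $\Theta$ as a divisor $\Theta_i$ on a generically finite cover of $\bG$, using $x_i$ and $g_i$. Over the algebraic closure of $\kk(\tau)$, where $\tau=g_2g_1^{-1}$, condition (3) and \eqref{e-siu} show that $\Theta_1$ and $\tau^*\Theta_2$ are equivalent. We can conjugate $x_1$ over $\kk(g_1)$ and $x_2$ over $\kk(g_2)$ independently, so the same holds for all conjugates of $\Theta_1$ and $\Theta_2$. Therefore $\Theta_1$ is equivalent to its norm on a model of $\bG$, and this norm is equivalent to its generic translate. It is arithmetically nef, and the Seshadri bound persists with another constant. By \eqref{e-pf}, it is pencil-free.

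\step{2}{$\bG$ is semi-abelian.}

We may assume that $Y$ dominates a compactification of $\bG$. Put $L=m\Theta+A$. Let $\Gamma$ be a generic complete intersection curve for a multiple of $L$, and let $\tau\in\bG$ be generic over its field of definition. By Step 1, $L\cdot\tau\Gamma\le CL\cdot\Gamma$. Each $\gamma\in\Gamma$ defines a valuation $v_\gamma$ of $\kk(\bG)$, by restriction to $\tau\Gamma$. Let $\omega$ be a right invariant volume form.

If $\gamma$ maps to $\bG$, then $v_\gamma$ is trivial or is a multiple of the order along a divisor of $\bG$, where $\omega$ is a unit. Otherwise $v_\gamma$ is the nontrivial restriction of the divisorial valuation $\bG\times\{\gamma\}$ of $\bG\times\Gamma$, so it is divisorial. Right invariant vector fields act through the first factor, so they do not decrease $v_\gamma$. Hence $\omega$ has a pole at $v_\gamma$.

Let $n_\Gamma$ be the number of points of the second kind. For $q\gg0$, (H2) gives a basis $f_1,\dots,f_N$ of $\kk(\bG)$ over $\kk(\bG)^q$ in $H^0(kL)$, with $k\le Cqm^{-\nu/d}$. Divide the form in (H3) by $\omega^{N(q-1)/2}$. The resulting function has degree zero on $\tau\Gamma$, so
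$$n_\Gamma(q-1)/2\le kL\cdot\tau\Gamma,\qquad\text{and}\qquad n_\Gamma\le Cm^{-\nu/d}L\cdot\Gamma .$$
Thus all divisors of $Y$ over the boundary of $\bG$ are null. As $\Theta$ is pencil-free, regular functions on $\bG$ are constant. In characteristic $p$ such a group is semi-abelian \cite[Proposition 2.2]{Bri}.

\step{3}{Contradiction.}

Write $\bG$ as a torus torsor over an abelian variety $A_0$. Embed $Y$ by Laurent polynomials over $\kk(A_0)$, and choose a smooth projective fan refining the normal fan of their joint Newton polytope. This gives a toric bundle $\overline\bG\to A_0$ such that $\overline\bG\dashrightarrow Y$ is defined off a set $\Sigma$ of codimension at least two containing no $\bG$-orbit. Replace $Y$ by the normalized graph, and let $\Theta'$ be the pushforward of $\Theta$ to $\overline\bG$. By the negativity lemma, $\Theta'-\Theta$ is effective and lies over $\Sigma$.

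No generic translate of a curve lies in $\Sigma$, so $\Theta'$ is nef. The curves $\tau\Gamma$ of Step 2 avoid $\Sigma$, so $\Theta'\cdot\Gamma=\Theta\cdot\tau\Gamma\le C\Theta\cdot\Gamma$. Hence $\Theta'\preceq C\Theta$.

For each closed orbit $A_u\cong A_0$ write $\Theta'\sim D_u+\theta_u$, where $D_u$ is a toric divisor disjoint from $A_u$ and $\theta_u$ comes from $A_0$. Since $\Theta'$ is nef, $D_u\ge0$ and $\theta_u$ is nef. A nef class on an abelian variety is numerically semiample, so $\theta_u\equiv0$ because $\Theta$ is pencil-free. On the strict transform of $A_u$, the nef divisor $\Theta$ is $\theta_u$ minus an effective divisor, so it equals $\theta_u$. By \eqref{l-tors}, $\theta_u$ is torsion. Hence all the $D_u$ are $\bQ$-linearly equivalent to $\Theta'$. They coincide, again because $\Theta$ is pencil-free. So they meet no closed orbit and are zero. This contradicts $\nu>0$.
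\end{proof}

\section{Nonvanishing}\label{s-nv}

We prove \eqref{t-m} by induction on the dimension of the fiber; for fibers of dimension zero it is trivial. Throughout this section we fix $n$ and assume \eqref{t-m} for fibers of dimension less than $n$.

\subsection{Descent}
Let $M$ be a Cartier divisor on a normal projective variety $X$. Call a fibration $f:X\dashrightarrow Y$ \emph{good} if its normalized fiber $\Phi$ has dimension $e<n$ and $(\Phi,M|_\Phi)$ is admissible and pencil-free. We represent $f$ by a flat morphism $X'\to Y$ with $Y$ normal, and we may replace $Y$ by higher models. For a generic curve $\Gamma\to Y$, let $X_\Gamma$ be the normalized reduced base change and $\lambda_\Gamma$ its function $\lambda$. Let $H$ and $A$ be ample on $X$ and $Y$.

\begin{lem}\label{l-desc}
Let $f$ be good.
\begin{enumerate}
\item There is a $\bQ$-Cartier divisor $M_Y$ such that $M-f^*M_Y$ is $\bQ$-effective and $\lambda_\Gamma(M)=M_Y\cdot\Gamma$ for all generic curves $\Gamma$.
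\item If $M$ is arithmetically nef, there is an arithmetically nef $\Theta=\Theta_Y$ with $\Theta/C\preceq M_Y\preceq C\Theta$ and $\lambda_\Gamma(mM+H)\le C(m\Theta+A)\cdot\Gamma$ for all $m$ and $\Gamma$.
\item In the situation of {\rm(2)}, let $W$ be the fiber of a fibration of $Y$, possibly $W=Y$. If $\Theta|_W$ is pencil-free, then so is $M$ on the fiber of the composite fibration.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{t-m} for a constant family, $M|_\Phi$ is $\bQ$-effective. After passing to a multiple, $M$ has a rational section $s$ which is regular on the normalized generic fiber. The powers of $s$ span the section ring on $\Phi$, since $M|_\Phi$ is pencil-free.

For a valuation $v$ of $\kk(Y)$, let $v(s)$ be the least order of $s$ at an extension of $v$ to $\kk(X)$. Locally on $Y$, choose a finite map $X'\to\bP^e_Y$ such that $\sO(1)(-M)$ is generated by sections $a_j$. Let $c_{ij}$ be the $i$-th coefficient of the characteristic polynomial of $sa_j$; it is a form over $\kk(Y)$. Then $v(s)=\min v(c_{ij})/i$, where $v$ of a form is the minimum over its coefficients. This formula is unchanged by extension of the valued field. Blowing up the corresponding fractional ideals, we find a $\bQ$-Cartier divisor $M_Y$ with $v(M_Y)=v(s)$.

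The divisor of $s$ minus $f^*M_Y$ is effective, and on $X_\Gamma$ its support contains no whole fiber. So $M-tF$ is $\bQ$-effective on $X_\Gamma$ for $t<M_Y\cdot\Gamma$, and is not for $t>M_Y\cdot\Gamma$. Now apply \eqref{t-m}.

(2) We may take $H$ very ample on $X'$. Let $\Theta^{(i)}$ be the pairing of $i$ copies of $M$ and $e+1-i$ copies of $H$, and let $\nu'=\nu(M|_\Phi)$. By \eqref{e-lambda}, $\lambda_\Gamma(mM+H)$ is within uniform constant factors of $\sum_im^{i-\nu'}\Theta^{(i)}\cdot\Gamma$. Its quotient by $m$ tends to $\lambda_\Gamma(M)$. So the terms with $i>\nu'+1$ vanish, and $\Theta=\Theta^{(\nu'+1)}$ works.

(3) A pencil $P\preceq CM$ is constant on the fibers of $f$. Up to Frobenius it comes from $W$, and (1) gives $P\preceq CM_Y$ on $W$.
\end{proof}

\subsection{Auxiliary linear systems}

\begin{notation}\label{n-main}
Let $(X,M)$ be admissible and let $f:X\dashrightarrow Y$ be good and separable. Assume that $\nu=\nu(\Theta)<d=\dim Y$, so that $M$ is not big. We take $M_Y$ Cartier and $A$ effective. By flatness, $X$ maps to the smooth locus of $Y$ outside codimension two. So $h_m$ is defined, by pullback to $X$, on Weil divisors, sheaves and linear systems of $Y$. By separability, \eqref{l-slope} bounds the slopes of $\Omega_Y$ and of its jet bundles. We have $h_m(M_Y),h_m(\Theta)\le C/m$ and $h_m(A)\le C$. By \eqref{e-siu} and \eqref{l-desc}, a linear system $S$ on $Y$ satisfies
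\begin{equation}\label{e-north}
S\preceq C\,h_m(S)\,(m\Theta+A).
\end{equation}
Let $\vartheta$ be the minimum of $\nu(\Theta|_W)/\dim W$ over the fibers $W$ of positive dimension of fibrations of $Y$. We call $Y$ \emph{stable} if only $W=Y$ attains the minimum.
\end{notation}

\begin{defn}
A \emph{differential system} is a collection of subspaces $T(a,t)\subset H^0(Y,aM_Y+tA)$, for integers $a,t\ge0$, such that
\begin{enumerate}
\item $T(a,t)T(a',t')\subset T(a+a',t+t')$, $1\in T(0,1)$, and $T(0,t)=H^0(tA)$ for $t\gg0$;
\item for each $m$, we have $T(a,t)\ne0$ if $t\gg0$ and $a\le mt$;
\item for some $c$ and $0\ne\chi\in T(0,c)$, we have $\chi^{|\alpha|}\partial^\alpha T(a,t)\subset T(a,t+c|\alpha|)$.
\end{enumerate}
The complete linear series form a differential system, by (H1).
\end{defn}

Fix $T$ and $0<\delta\le1$, and let $m$ be a power of $p$ which is large in terms of both. \emph{The constants $C$ below do not depend on $T$, $\delta$ or $m$.} Say that a linear system $S$ on $Y$ has \emph{size at most $k$} if $h_m(S)\le k$ and
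$$gS\subset T(a,t)\quad\text{for some }g\in\kk(Y)^\times,\ a\le km,\ t\le k\delta m .$$
Size is subadditive under products. Let $w$ be the supremum of $(S^d)^{1/d}/k$ over systems of size at most $k$, where $S^d$ is the intersection number. By \eqref{e-north},
$$w\le Cm^{\nu/d},$$
which is negligible compared with $\delta m$.

The system $H^0(j(\lfloor\delta m\rfloor\Theta+A))$ has size at most $Cj$ for $j\gg0$. Multiply it by a power of a system which nearly attains $w$. For a large power $l$ of $p$, we obtain a birational system $G\subset T(a_0,t_0)$ with $a_0\le lm$, $t_0\le l\delta m$ and $h_m(G)\le l$, such that
\begin{equation}\label{e-G}
G^d\ge(lw/C)^d,\qquad G^e\cdot W\ge(l/C)^e\lfloor\delta m\rfloor^{\nu(\Theta|_W)}
\end{equation}
for all $W$ of dimension $e$ through a generic point. If $S$ has size at most $k$, the definition of $w$ gives $(S/k+G/l)^d\le(2w)^d$. Hence
\begin{equation}\label{e-size}
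S\cdot G^{d-1}\le C\,(k/l)\,G^d .
\end{equation}

Put $Q=lm$. Choose nonzero $u\in T(Q,l)$ and $v\in T(2Q,l)$, and put $\varphi=v/u$. Let $Y_G$ be the image of $Y$ under $G$. For $1\le r\le d+2$, consider $Y^r\times\bP^{r-1}$ with coordinates $(x_1,\dots,x_r)$ and $[z_1:\dots:z_r]$, and put $y_i=z_i^Q\varphi(x_i)$. Let $Z_r$ be the normalization of $Y_G^r\times\bP^{r-1}_y$ in its function field. Let $N_r$ be the pullback of $G\boxtimes\dots\boxtimes G\boxtimes\sO(1)$, an ample divisor. Its linear series are preserved by permutations and by the torus which rescales the $z_i$. For $r=1$ we recover $(Y,G)$. Below, $G^{[k]}$ is the span of the $k$-fold products of elements of $G$.

\begin{lem}\label{l-J}
For each fixed $R$ and $m\gg0$, the divisor $N_r$ satisfies $(J)$ up to $Rlw$, with a constant $C$ independent of $R$.
\end{lem}
\begin{proof}
Put
$$U_k=\bigoplus_{a_1+\dots+a_r=kQ}z_1^{a_1}\cdots z_r^{a_r}\bigotimes_{i=1}^rG^{[k]}\,T(kQ+a_i,kl).$$
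These spaces form a graded ring whose ratios generate $\kk(Z_r)$. The space $U_1$ contains the sections $G^{\otimes r}u(x_1)\cdots u(x_r)\langle y_1,\dots,y_r\rangle$, and the section ring of $N_r$ is finite over the ring they generate. So multiplication by a fixed element embeds $H^0(kN_r)$ in $U_{k+k_0}$ for all $k$. We may ignore $k_0$.

Take Taylor expansions up to an order $o\le kRlw$, substituting $z_i(1+\zeta_i)$ for $z_i$. Let $I'$ be any subspace of the span of the vectors $\sigma\cdot\mathrm{jet}(\sigma')$ with $\sigma,\sigma'\in U_k$. By \eqref{l-count}, it is enough to bound the $N_r$-degree of $\det I'$ by $Ck\rk I'$ times that of $N_r$. The relevant curve class is a positive combination of classes of two kinds.

The first is a line in a fiber $\bP^{r-1}$. There the bound is clear, because the entries have degree $2kQ$ in $z$. The second is the curve $G^{d-1}$ in a slice on which $y$ and all $x_j$, $j\ne i$, are general constants. On this slice $z_i$ is a constant multiple of $\varphi^{-1/Q}$. After multiplication by $v^{2k}$, our vectors are linear combinations of constant vectors tensored with
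$$u^{(a+a')/Q}\,v^{2k-(a+a')/Q}\,g\cdot z_i^{-a'}\mathrm{jet}(z_i^{a'}g'),$$
where $g\in G^{[k]}T(kQ+a,kl)$ and $g'\in G^{[k]}T(kQ+a',kl)$. After a further multiplication by $\chi^o$, the $Q$-th powers of all entries lie in
$$T\big(Q(6kQ+2ka_0),\,t\big),\qquad t\le CQkl\delta m .$$

Next put $D_k=kD_G+kQM_Y+klA$, where $D_G$ is the least Weil divisor with $G\subset H^0(D_G)$. Then $z_i^{a'}g'$ is a section of $D_k$, of weight $a'$, on the $\mathbb G_m$-torsor attached to $M_Y$. The equivariant jet bundle of $D_k$ on this torsor descends to a bundle $\sP$ on the smooth locus of $Y$, filtered by copies of $\mathrm{Sym}^j\Omega_Y(D_k)$ with $j\le o$. The displayed vectors are thus sections of one bundle, the pullback of $\sP(D_k+4kQM_Y+2klA)$. Its strong slopes are at most $Ckl$.

Hence on the slice, the $Q$-th powers of the elements of $\det I'$ form a system of size at most $CQkl\rk I'$. Now \eqref{e-size} gives the required bound.
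\end{proof}

\begin{lem}\label{l-sesh}
We have $\eps(m\Theta+A)\ge m^\vartheta/C$ for all $m\ge1$. If $Y$ is stable, then $\eps(G)\ge lw/C$. Moreover, if $Y$ is stable, $R$ is fixed and $m\gg0$, then no fiber $W$ of dimension $0<e<d$ satisfies $G^e\cdot W\le R(lw)^e$.
\end{lem}
\begin{proof}
The last claim follows from \eqref{e-G}. As $\eps(G)\le lw$, \eqref{p-fib} and \eqref{l-J} give a fiber $W$ of dimension $e>0$ with $G^e\cdot W\le C\eps(G)^e$. In the stable case $W=Y$, which proves the second claim. In general take the complete system and $\delta=1$. Then $\eps(G)\ge lm^\vartheta/C$ by \eqref{e-G}, and \eqref{e-north} proves the first claim for large powers of $p$. Monotonicity gives it for all $m$.
\end{proof}

For stable $Y$ and any $m\ge1$, it follows from \eqref{e-sesh} and \eqref{e-north} that
\begin{equation}\label{e-width}
\ord_\xi\sigma\le C\,h_m(S)\,m^{\nu/d}\qquad\text{for }0\ne\sigma\in S .
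\end{equation}
Note also that a nonzero element of $S_1\otimes\dots\otimes S_r$ has order, at a point, at most the sum of the maximal orders in the factors. To see this, choose bases with distinct leading monomials.

\subsection{A rational section}
In this subsection and the next, $Y$ is stable and $\nu>0$.

\begin{lem}\label{l-frob}
For $2\le r\le d+2$ we have $lw/C\le\eps(N_r)\le Clw$.
\end{lem}
\begin{proof}
Projecting curves to the factors shows that $\eps(N_r)\ge\min(\eps(G),Q)$.

Suppose that $\eps(N_r)>Rlw$ for a large constant $R$. By (H2), for $k\gg0$ the space $U_k$ spans $\kk(Z_r)$ over its $q$-th powers, for some $q$ with $kRlw/C\le q\le kRlw$. Fix the residues of the exponents $a_i$ modulo $q$. We find $N=q^{dr}$ tensors
$$\sigma_j=f_{1j}\otimes\dots\otimes f_{rj},\qquad f_{ij}\in G^{[k]}T(kQ+a_{ij},kl),$$
which form a basis of $\kk(Y^r)$ over its $q$-th powers. Here $\sum_ia_{ij}=kQ$, and $a_{ij}$ modulo $q$ is independent of $j$. Let $\mathcal D=\Wr(\sigma_1,\dots,\sigma_N)\ne0$.

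As a function of $x_i$, the determinant $\mathcal D$ is a combination of products of Wronskians of the $f_{ij}$, by Laplace expansion. Since $q$-th powers commute with $j_q$, (H3) bounds its poles by $\sum_j(D_k+a_{ij}M_Y)+\frac12N(q-1)K_Y$. Together with the axioms of $T$, this shows that $\mathcal D\in S_1\otimes\dots\otimes S_r$ with each $S_i$ of size at most $CNkl$. By \eqref{e-sesh} and \eqref{e-size}, its order at a general point of the small diagonal is at most $CNklw$.

On the other hand, put $K=\kk(Y)$. Then $\mathcal D$ is the determinant of the coordinates of the $\sigma_j$ in the monomial basis, and these coordinates are $q$-th powers. On the small diagonal, the rank of this matrix is the $K^q$-rank of the images of the $\sigma_j$ in $K\otimes_{K^q}\dots\otimes_{K^q}K$. So it is at most the dimension of the $\kk$-span $I$ of the vectors
$$f_{1j}\cdot j_q(f_{2j})\otimes\dots\otimes j_q(f_{rj}).$$
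By the conditions on the $a_{ij}$, these vectors are sections of a single bundle with strong slopes at most $Ckl$. Up to a common power of $\chi$, their entries lie in a single $T(a,t)$ with $a\le Cklm$ and $t\le Ckl\delta m$. So $\det I'$ has size at most $Ckl\rk I'$ for all $I'\subset I$. By \eqref{e-size} and \eqref{l-count},
$$\dim I\le Cq^{d(r-1)}(klw)^d\le CR^{-d}N\le N/2 .$$
Therefore $\mathcal D$ has order at least $qN/2$ along the small diagonal. Comparing the two bounds gives $q\le Cklw$, so $R\le C$.
\end{proof}

\begin{prop}\label{p-sec}
After replacing $M$ by a multiple, there is $s\in\kk(Y)^\times$ with the following properties.
\begin{enumerate}
\item The positive and negative parts of $M_Y+\dv s$ have $h_m=O(1/m)$.
\item For every differential system $T$ and every $\delta>0$ there are positive integers $a,b,t$ with $a\le Cb$ and $t\le C\delta b$, and $0\ne\sigma\in T(a,t)$, such that $s^b\sigma\in T(a+b,t)$.
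\end{enumerate}
\end{prop}
\begin{proof}
Fix $T$ and $\delta$. Apply \eqref{p-fib} to $N_r$ for $r=d+2,\dots,2$ in turn, with $t_0=R_rlw$ for a large constant $R_r$. We get fibers $\Phi_r\subset Z_r$ of dimension $e_r>0$ with
$$N_r^{e_r}\cdot\Phi_r\le C(lw)^{e_r}.$$
These fibrations are preserved by the torus and by permutations.

The degree of a fibered variety is at least the product of the degrees of its fiber and of its image. So by \eqref{e-sesh} and \eqref{l-frob}, a bound of the same form holds for the images and fibers of $\Phi_r$ under the maps $Z_r\dashrightarrow Z_{r'}$ which forget some indices. By \eqref{e-sesh} again, we may choose $R_{r-1}$ so large that each map $Z_r\dashrightarrow Z_{r-1}$ sends $\Phi_r$ into $\Phi_{r-1}$.

\step{1}{$\Phi_2$ is not generically finite over its image in the second factor $Y$.}

Suppose that it is. Birationally, $Z_r$ is a fiber product of copies of $Z_2$ over any one factor $Y$. So each $\Phi_r$ is generically finite over its image in each factor, and $d\ge e_2\ge\dots\ge e_{d+2}\ge1$. Choose $r\ge3$ with $e_r=e_{r-1}$, and let $W$ be the image of $\Phi_r$ in the first factor. Forgetting an index $j\ge2$ does not change $W$. Thus $W$ depends neither on $x_j$ nor on $z$, and it is the fiber of a fibration of $Y$. By \eqref{l-sesh}, $W=Y$. Hence $e_2=e_3=d$.

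The images $\Psi_2\subset Y^2$ and $\Psi_3\subset Y^3$ now satisfy (1) and (2) of \eqref{p-group}. The divisor $\lfloor\delta m\rfloor(\Theta\boxtimes\Theta)+A\boxtimes A$ has degree at most $Cm^\nu$ on $\Psi_2$, which gives (3) for $m\gg0$. This contradicts \eqref{p-group}.

\step{2}{Construction of $s$.}

Fix a general closed point $x_2$ and put $z=z_1/z_2$. By Step 1, $Y\times\mathbb G_m$ has a fibration preserved by $\mathbb G_m$, whose fiber $\Phi$ has dimension $e'>0$ and degree at most $C(lw)^{e'}$. The orbits have degree $Q\gg lw$, so $\Phi$ is generically finite over its image in $Y$. That image is the fiber of a fibration, so it is $Y$ by \eqref{l-sesh}.

The base of the fibration is therefore a curve on which $\mathbb G_m$ acts nontrivially. Its function field contains an eigenfunction $z^e/g$ with $g\in\kk(Y)^\times$ and $e>0$. For $e$ minimal, $\Phi$ is given by $z^e=cg$ and has degree $e$ over $Y$. On $\Phi$, the function $(y_1/y_2)^e$ is a constant multiple of $\psi=g^Q\varphi^e$. The bound on the degree of $\Phi$ thus gives
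$$e\le C,\qquad\langle1,\psi\rangle\cdot G^{d-1}\le CG^d .$$
So $\langle1,\psi\rangle\preceq CG$ by \eqref{e-siu}. In the identity
$$Q(eM_Y-\dv g)=e(\dv v+2QM_Y+lA)-e(\dv u+QM_Y+lA)-\dv\psi,$$
the right side is a difference of effective divisors with $h_m\le Cl$. So the positive and negative parts of $eM_Y-\dv g$ have $h_m\le C/m$. As $m$ is large, their pullbacks to $X$ are null.

We do this once for the complete system, put $s=1/g$, and replace $M$ by $eM$. This gives (1).

\step{3}{Proof of $(2)$.}

Now run the construction for arbitrary $T$ and $\delta$. The system $\langle1,gs^e\rangle$ has $h_m\le C/m$, so $gs^e$ is constant by \eqref{e-width}. Since $G$ is birational and $\langle1,\psi\rangle\preceq CG$, for $j\gg0$ there is $\sigma_0\ne0$ such that $\sigma_0$ and $\psi^j\sigma_0$ lie in $G^{[Cj]}$. Put
$$\sigma=\psi^j\sigma_0u^{ej},\quad b=ejQ,\quad a=Cja_0+b,\quad t=Cjt_0+ejl .$$
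Then $\sigma\in T(a,t)$, and $s^b\sigma$ is a constant multiple of $\sigma_0v^{ej}\in T(a+b,t)$.
\end{proof}

\subsection{Removing the poles}

\begin{prop}\label{p-poles}
Suppose that $Y$ is the geometric generic fiber of a normal projective family $\sY\to\Gamma$ over a smooth curve, and that $M_Y$ is the restriction of a pseudo-effective $\bQ$-Cartier divisor $\sM$. Then $\sM+\eta F$ is $\bQ$-effective for all rational $\eta>0$.
\end{prop}
\begin{proof}
Let $\kk_0$ be the ground field of $\Gamma$ and $K=\kk_0(\Gamma)$, so that $\kk=\overline K$. After taking a multiple and a finite base change, $\sM$ is Cartier and $s$ is defined over $K$. Let $A$ be ample on $\sY$ and contain a fiber.

Let $E_1,\dots,E_N$ be prime divisors which include the components of $\sM+\dv s$, and such that the vertical ones make up a nonempty union of fibers. Choose real numbers $\lambda_i\ge0$ with maximal sum such that
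$$\Lambda=\sM-\sum\lambda_iE_i$$
is pseudo-effective, meaning that $\Lambda+\delta A$ is big for all $\delta>0$. Put $E(a,t)=H^0(\sY,\lfloor a\Lambda\rfloor+tA)$. The $\kk$-spans $T(a,t)$ of these spaces form a differential system, by (H1).

We let $\delta\to0$, and write $o(b)$ for a quantity whose ratio to $b$ tends to $0$. The \emph{mass} of an effective combination of the $E_i$ and of fibers is the sum of its coefficients. By maximality and passage to the limit:
\begin{itemize}
\item[$(*)$] if $D$ is such a combination and $D\preceq a\Lambda+tA$, with $a\le Cb$ and $t=o(b)$, then $D$ has mass $o(b)$.
\end{itemize}

\step{1}{There are $a\le Cb$ and $t\le C\delta b$, with $b$ arbitrarily large, such that $U=s^bT(a,t)$ and $V=T(a+b,t)$ satisfy $\dim U,\dim V\le C\dim(U\cap V)$.}

Take $a',b',t',\sigma$ from \eqref{p-sec} and put $P_j=T(j(a'+b'),jt')$. As $\dim P_j=O(j^d)$, we have $\dim P_{4j}\le4^{d+1}\dim P_j$ for infinitely many $j$. Put $a=j(2a'+b')$, $b=jb'$ and $t=2jt'$. Then $U\cap V$ contains $s^b\sigma^jP_j$, and both $U$ and $V$ embed in $P_{4j}$.

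\step{2}{There is a divisor $D_\Gamma\ge0$ on $\Gamma$ of degree $o(b)$ such that the following spaces of functions on $Y\times Y$ have nonzero intersection:}
\begin{align*}
R_1&=H^0(D_\Gamma)\cdot\big(E(a+b,t)\otimes s^bE(a,t)\big),\\
R_2&=H^0(D_\Gamma)\cdot\big(s^bE(a,t)\otimes E(a+b,t)\big).
\end{align*}

Let $\rho=\dim U\dim V$. Each $R_i$ has dimension at least $\rho\,h^0(D_\Gamma)$ over $\kk_0$. By Step 1, the $K$-span of $R_1+R_2$ has dimension at most $(2-1/C)\rho$.

Filter $R_1+R_2$ by the leading monomial $\alpha$, in graded lexicographic order, of the Taylor expansion along the diagonal. For $m=\lfloor1/\delta\rfloor$, point (1) of \eqref{p-sec} gives $h_m(U+V)\le Cb/m$. So $|\alpha|=o(b)$ by \eqref{e-width}. By (H1), the leading coefficient divided by $s^b$ is, up to a fixed factor, a section on $\sY$ of
$$(2a+b)\Lambda+o(b)A+D_\Gamma .$$
By $(*)$, such a section vanishes on at most $\deg D_\Gamma+o(b)$ fibers. Vanishing on a general fiber imposes at most $\rho'$ conditions on a space of sections of $K$-rank $\rho'$. Summing over $\alpha$, we get
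$$\dim_{\kk_0}(R_1+R_2)\le(2-1/C)\,\rho\,\big(\deg D_\Gamma+o(b)\big).$$
This is less than $2\rho\,h^0(D_\Gamma)$ for a suitable degree $o(b)$.

\step{3}{Conclusion.}

Write a nonzero element of $R_1\cap R_2$ as
$$\Xi_1(x,y)\,s(y)^b=\Xi_2(x,y)\,s(x)^b .$$
Let $P$ be the moving part of $E(a,t)E(a+b,t)$, which is birational for large $b$. By $(*)$ and \eqref{e-lambda}, $P^{d+1}\le o(b)\,P^d\cdot F$. Let $y$ run along a general complete intersection curve for $P$. If it has degree $k$ over $\Gamma$, then its $P$-degree is $o(kb)$.

Take the norms of $\Xi_1(\cdot,y)$ and $\Xi_2(\cdot,y)$ down to $\sY$, and multiply them by suitable elements of $K$. We obtain nonzero sections $\sigma_1$ of $k(a+b)\Lambda+t'A$ and $\sigma_2$ of $ka\Lambda+t'A$, with $t'=o(kb)$, such that $\sigma_1/\sigma_2=gs^{kb}$ for some $g\in K^\times$. So the negative part of
$$kb(\Lambda+\dv s)+\dv g$$
is contained in the zero divisor of $\sigma_2$. It is a combination of the $E_i$ and of fibers, so it has mass $o(kb)$.

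Let $\delta\to0$, and recall that $\sM\ge\Lambda$. We conclude that the horizontal part of $\sM+\dv s$ is effective. Moreover, let $\mu_c$ be the largest number with $\sM+\dv s\ge\mu_cF_c$ near the fiber $F_c$. Since $\dv g$ has degree zero on $\Gamma$, we get $\sum_c\mu_c\ge0$. The proposition follows.
\end{proof}

\subsection{Enlarging the fibers}

\begin{lem}\label{l-enl}
In \eqref{n-main}, assume that $\dim X=n$ and $\vartheta>0$. Let $Y\dashrightarrow B$ be a fibration with $b=\dim B>0$ whose fiber $W$ attains $\vartheta$. Then $X\dashrightarrow B$ is good and separable, and $\Theta_B$ has positive degree on every generic curve.
\end{lem}
\begin{proof}
We may assume that $Y\to B$ is a morphism. Let $W$ lie over the generic point $\beta$, and let $\Phi\subset X$ be the fiber over $\beta$. In this proof constants are independent of $j$ and $m$.

\step{1}{For every $j$ and all $m\gg j$, there are $k$ and sections of $Ck(m\Theta+A)$ which have order at least $kj$ along $W$ and cut out $W$ near its generic point.}

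For $k\gg0$, lying in $\fm_\beta^{k(j+1)}\sO_Y$ imposes at most $Cj^bk^dm^{\vartheta(d-b)}$ conditions on sections of $k(m\Theta+A)$. Let $W'\supsetneq W$ be a subvariety. By the Seshadri bound \eqref{l-sesh} at a generic point of $W'$, having order at least $k$ along $W'$ imposes at least $k^dm^{\vartheta(d-b+1)}/C$ conditions. So some section has order at least $k(j+1)$ along $W$ and less than $k$ along $W'$. One of its derivatives of order less than $k$ is nonzero on $W'$, and by (H1) it gives a section of $Ck(m\Theta+A)$. By noetherian induction finitely many such sections suffice, and we raise them to a common degree.

\step{2}{$X\dashrightarrow B$ is good.}

Conditions (A1) and (A3) pass to the normalization $\widetilde\Phi$. It is pencil-free by \eqref{l-sesh}, \eqref{e-pf} and \eqref{l-desc}. For (A2) we use $F$-adjunction, in the manner of \cite{Sch}.

Let $(R,\fp)$ be the local ring of $X$ at the generic point of $\Phi$. It is regular of dimension $b$. Step 1 gives sections of $CkL_m$ which generate a $\fp$-primary ideal contained in $\fp^{kj}$. Take a longest product of them which is not in $\fp^{[q]}$; it has at most $bq/kj$ factors. Multiply it by a bounded number of fixed sections generating $\fp$ to reach the socle of $R/\fp^{[q]}$. We obtain a section $\tau$ of $O(q/j)L_m+O(1)H$ which generates this socle.

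By (A2) there are $m'$ and Cartier divisors $D_q\ge(q-1)K_X$, with equality near the generic point of $\Phi$, such that $D_q/q$ tends to $m'M+\eta H$ within the span of $M$ and $H$. Premultiplying the trace of Frobenius by $\tau$ gives a $q^{-1}$-linear map
$$\sO_X(-D_q-\dv\tau)\to\sO_X .$$
By the choice of $\tau$, it preserves the ideal of $\Phi$ and induces a nonzero map on $\Phi$. This map extends to $\widetilde\Phi$, where duality identifies it with a section of $D_q+\dv\tau-(q-1)K_{\widetilde\Phi}$. For $q\gg0$, it follows that $m''M+(2\eta+C/j)H-K_{\widetilde\Phi}$ is $\bQ$-effective for some $m''$. This is (A2).

\step{3}{$\eps(m\Theta_B+A_B)\ge j/C$ for $m\gg j$, where $A_B$ is ample on $B$.}

Let $\Gamma$ be the normalization of a curve with multiplicity $\mu$ at $\beta$. One of the sections of $CkL_m$ in Step 2 is nonzero on $X_\Gamma$. It vanishes along the fibers above $\beta$ to total order at least $kj\mu/C$. So $\lambda_\Gamma(L_m)\ge j\mu/C$, and we apply \eqref{l-desc} to $X\dashrightarrow B$. Letting $j\to\infty$ shows also that $\Theta_B\cdot\Gamma>0$.

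\step{4}{$X\dashrightarrow B$ is separable.}

Put $K=\kk(B)$ and $E=\kk(X)$. Let $\mathfrak n_q$ be the kernel of $E\otimes_KK^{1/q}\to E^{1/q}$, and let $P_q$ be the linear system on $\Phi$ given by its Pl\"ucker coordinates in a $K$-basis of $K^{1/q}$. Suppose that $E/K$ is inseparable. Then for some $q_0$ we have $0\ne\mathfrak n_q=\mathfrak n_{q_0}\otimes_{K^{1/q_0}}K^{1/q}$ for all $q\ge q_0$. Thus $P_q=(q/q_0)^bP_{q_0}$ as divisor classes. The subspace $\mathfrak n_{q_0}$ is not defined over $K$, and $K$ is algebraically closed in $E$. So $P_{q_0}$ moves.

By Step 3 and (H2), for $q\gg0$ there is a basis of $K$ over $K^q$ in $H^0(k(m\Theta_B+A_B))$ with $k\le Cq/j$. Let $I$ be the span of the vectors $j_q$ of these functions, computed on $X$. By \eqref{l-slope}, $h_m(\det I)\le Cq^{b+1}/j$. By (H2), $\det I$ restricts to $qP_q$ on $\Phi$. So \eqref{e-siu} gives $P_{q_0}\preceq(C/j)L_m$ on $\Phi$. Intersect with $M^{\nu'}H^{\dim\Phi-\nu'-1}$, where $\nu'=\nu(M|_\Phi)$, and let $j\to\infty$. We find that $P_{q_0}$ is null, which contradicts Step 2.
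\end{proof}

\begin{prop}\label{p-base}
Let $(X,M)$ be admissible of dimension $n$, with $M\not\equiv0$. There is a good separable fibration $X\dashrightarrow Y$ with $\dim Y>0$ such that either $\Theta$ is big, or $Y$ is stable with $0<\nu(\Theta)<\dim Y$.
\end{prop}
\begin{proof}
Start with the nef reduction $X\dashrightarrow Y$ \cite[Theorem 2.9]{CTX}. It is proper over an open subset of $Y$, and it contracts exactly the generic curves of $M$-degree zero. Let $\Phi$ be its normalized fiber, of dimension $e$, so that $M|_\Phi\equiv0$.

By \cite[Theorem 1.1]{Tan}, applied to the regular locus of the generic fiber, $K_X|_\Phi=K_\Phi+D$ with $D\ge0$, and $D\ne0$ if the fibration is inseparable. So $(\Phi,M|_\Phi)$ is admissible. If $e>0$, then (A2) gives $(K_\Phi+D)\cdot H^{e-1}\le0$, while (A3) and \cite{MM} give $K_\Phi\cdot H^{e-1}\ge0$. Hence $D=0$, and the fibration is good and separable.

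If $\Theta\cdot\Gamma=0$ for a generic curve, then $M\equiv0$ on $X_\Gamma$, which is impossible. So $\vartheta>0$. As long as $\Theta$ is not big and $Y$ is not stable, \eqref{l-enl} replaces $Y$ by a base of smaller dimension with the same properties.
\end{proof}

\subsection{Proof of Theorem \ref{t-m}}
Let $(X,M)$ be the normalized fiber, of dimension $n$. By taking norms, we may prove the statement after a finite base change.

If $M\equiv0$, then $M$ is torsion by \eqref{l-tors}. So $\sM\sim_\bQ D+D_\Gamma$, where $D_\Gamma$ comes from $\Gamma$ and $D\ge0$ is vertical and contains no whole fiber in its support. Zariski's lemma, on a general surface section, shows that $\deg D_\Gamma\ge0$. This proves the claim.

Otherwise take $X\dashrightarrow Y$ as in \eqref{p-base}. Since $M$ is pencil-free, $\Theta$ is not big, so $Y$ is stable. After a base change, this fibration extends to a good fibration $\sX\dashrightarrow\sY$ over $\Gamma$. By \eqref{l-desc}, $\sM$ descends to a divisor $\sM_\sY$ which extends $M_Y$. It has non-negative degree on all generic curves, so it is pseudo-effective. By \eqref{p-poles}, $\sM_\sY+\eta F$ is $\bQ$-effective. Hence so is $\sM+\eta F$. \qed

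\section{Geometric consequences}\label{s-geo}

\subsection{Proof of Theorem \ref{t-one}}
A Cartier multiple of $K_X+\Delta$ is admissible, so it is enough to prove the following.

\begin{thm}\label{t-general}
If $(X,M)$ is admissible, then $\kappa(M)\ge0$. If $g:X\dashrightarrow Z$ is dominant and $g^*H_Z\preceq CM$ for an ample divisor $H_Z$, then $\kappa(M)\ge\dim Z$.
\end{thm}
\begin{proof}
If $M$ is pencil-free, then $Z$ is a point, and $\kappa(M)\ge0$ by \eqref{t-m} for $X\times\bP^1$.

Otherwise take $X\dashrightarrow Y$ as in \eqref{p-base}. The stable case is excluded by \eqref{l-sesh}, \eqref{e-pf} and \eqref{l-desc}. So $M_Y$ is big, and $\kappa(M)\ge\dim Y$. The map $g$ is constant on the fibers over $Y$, since $M$ is pencil-free on them. Hence $\dim Y\ge\dim Z$.
\end{proof}

\subsection{Proof of Theorem \ref{t-two}}
We may assume that $\dim X>0$. Let $X'$ be a minimal model and $M$ a Cartier multiple of $K_{X'}$. As $\kappa(M)=0$, \eqref{t-general} shows that $M$ is pencil-free.

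Let $a:X\to A$ be the Albanese morphism. By Igusa's theorem \cite[Th\'eor\`eme 4]{Ser}, the space $I=H^0(A,\Omega_A)$ injects into $H^0(X,\Omega_X)$. These forms are regular on the smooth locus of $X'$. By \eqref{l-slope}, $h_m(\det I)=O(1/m)$, so the system $\det I$ does not move. By Cramer's rule, the $\kk(X)$-linear relations among a basis of $I$ are then spanned by relations with constant coefficients, and there are none. Thus $a^*\Omega_A\to\Omega_X$ is injective, and $a$ is surjective and separable. Since $b_1(X)=2\dim A$, this proves (1).

If $b_1(X)=2\dim X$, then $a$ is generically finite. A smooth projective variety with $\kappa=0$ and generically finite Albanese morphism is birational to an abelian variety \cite[Theorem 0.2]{HPZ}. The converse is clear. \qed

\begin{thebibliography}{CEKZ}
\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).
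\bibitem[Bau]{Bau} J. Baudin, \emph{On the Albanese morphism of varieties with Frobenius stable Kodaira dimension zero}, arXiv:2401.06074.
\bibitem[BWX]{BWX} F. Bernasconi, J. Witaszek and Z. Xu, \emph{Abundance for threefolds in characteristic $p>42$}, arXiv:2610.10439.
\bibitem[Bri]{Bri} M. Brion, \emph{Anti-affine algebraic groups}, J. Algebra 321 (2009).
\bibitem[CP]{CP} F. Campana and T. Peternell, \emph{Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, Bull. Soc. Math. France 139 (2011).
\bibitem[CEKZ]{CEKZ} P. Cascini, S. Ejiri, J. Koll\'ar and L. Zhang, \emph{Subadditivity of Kodaira dimension does not hold in positive characteristic}, arXiv:2003.13206.
\bibitem[CTX]{CTX} P. Cascini, H. Tanaka and C. Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
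\bibitem[EP]{EP} S. Ejiri and Zs. Patakfalvi, \emph{The Demailly--Peternell--Schneider conjecture is true in positive characteristic}, arXiv:2305.02157.
\bibitem[Eke]{Eke} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[FL]{FL} M. Fulger and B. Lehmann, \emph{Zariski decompositions of numerical cycle classes}, J. Algebraic Geom. 26 (2017).
\bibitem[HP]{HP} C. Hacon and Zs. Patakfalvi, \emph{Generic vanishing in characteristic $p>0$ and the characterization of ordinary abelian varieties}, Amer. J. Math. 138 (2016).
\bibitem[HPZ]{HPZ} C. Hacon, Zs. Patakfalvi and L. Zhang, \emph{Birational characterization of abelian varieties and ordinary abelian varieties in characteristic $p>0$}, Duke Math. J. 168 (2019).
\bibitem[KK]{KK} K. Kaveh and A. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).
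\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).
\bibitem[Lan04]{Lan04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[Lan15]{Lan15} A. Langer, \emph{Generic positivity and foliations in positive characteristic}, Adv. Math. 277 (2015).
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[MM]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).
\bibitem[Mor]{Mor} A. Moriwaki, \emph{A note on Bogomolov--Gieseker's inequality in positive characteristic}, Duke Math. J. 64 (1991).
\bibitem[OAI]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026, \url{github.com/openai/math}.
\bibitem[Pil]{Pil} A. Pillay, \emph{Geometric stability theory}, Oxford University Press, 1996.
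\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. 36 (1984).
\bibitem[Sch]{Sch} K. Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Quelques propri\'et\'es des vari\'et\'es ab\'eliennes en caract\'eristique $p$}, Amer. J. Math. 80 (1958).
\bibitem[Tan]{Tan} H. Tanaka, \emph{Behavior of canonical divisors under purely inseparable base changes}, J. Reine Angew. Math. 744 (2018).
\bibitem[XZ]{XZ} C. Xu and L. Zhang, \emph{Nonvanishing for $3$-folds in characteristic $p>5$}, Duke Math. J. 168 (2019).
\end{thebibliography}

\end{document}
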